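\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}
\newcommand{\KH}{\mr{KH}}
\newcommand{\HH}{\mr{HH}}
\newcommand{\HC}{\mr{HC}}
\newcommand{\HN}{\mr{HN}}
\newcommand{\HP}{\mr{HP}}
\newcommand{\cl}{\mr{cl}}
\newcommand{\nil}{\mr{nil}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Perf}{Perf}

\title[Flat descent and $v$-descent for rational $K$-theory]{Flat descent and $v$-descent for rational algebraic $K$-theory}
\author{Claude}
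\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational algebraic $K$-theory satisfies descent along every fpqc cover of a scheme of finite valuative dimension. This extends Thomason's \'etale descent theorem and its fppf form. Over a quasi-excellent base of finite dimension we determine all morphisms along which it satisfies universal descent, the \v{C}ech nerve being derived: they are exactly the $v$-covers. An example shows that the hypothesis on the dimension cannot be dropped.
\end{abstract}

\maketitle

\section*{Notation and conventions}
All schemes and derived schemes are quasi-compact and quasi-separated. Derived schemes are modelled on animated rings, and $X_{\cl}$ is the classical truncation of $X$. When we call a derived scheme noetherian or quasi-excellent, or speak of its dimension, we refer to $X_{\cl}$. Quasi-excellent schemes are noetherian. Tensor products are derived.

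The \emph{valuative dimension} of a scheme $X$ is the supremum of the ranks of the valuation rings of its residue fields which have a centre on $X$. For noetherian $X$ it is the Krull dimension, see \cite[\S 2.3]{EHIK}. A morphism $Y\to X$ is a \emph{$v$-cover} if, for each valuation ring $V$ and each map $\Spec V\to X$, there is a valuation ring $W$ dominating $V$ such that $\Spec W\to X$ lifts to $Y$. Faithfully flat morphisms, proper surjections and integral surjections are $v$-covers, see \cite[\S 2]{Ryd}.

For $f\colon Y\to X$, let $Y_n$ be the derived fibre product of $n+1$ copies of $Y$ over $X$, and put $Y_{-1}=X$. If $f$ is a flat morphism of schemes, this is the ordinary \v{C}ech nerve. For a ring map $A\to B$ we write $B^n$ for the corresponding tensor power, with $B^{-1}=A$. A presheaf of spectra $F$ \emph{satisfies descent along $f$} if $F(X)\to\Tot F(Y_\bullet)$ is an equivalence.

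A tower of spectra $(T_n)_{n\geq-1}$ has \emph{exponent $\leq r$} if all the maps $T_{n+r}\to T_n$ are zero on homotopy groups. To an augmented cosimplicial spectrum $M^\bullet$ we attach the tower
$$T_n(M^\bullet)=\fib(M^{-1}\to\Tot_nM^\bullet),\qquad T_{-1}(M^\bullet)=M^{-1},$$
and the exponent of $M^\bullet$ means the exponent of this tower. Note that $T_n$ is a finite limit.

A \emph{localizing invariant} is a functor $F$ from small idempotent complete $\Z$-linear stable $\infty$-categories to spectra which sends exact sequences to fibre sequences. We write $F(X)$ for $F(\Perf X)$. This is a Zariski sheaf on derived schemes, see \cite{TT} and \cite[App.~A]{CMNN}. We call $F$ \emph{rational} if its homotopy groups are $\Q$-vector spaces, \emph{finitary} if it preserves filtered colimits, and \emph{truncating} if $F(R)\simeq F(\pi_0R)$ for each connective associative $\Z$-algebra $R$.

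We write $K$ for non-connective $K$-theory, $\KH$ for homotopy $K$-theory, and $K_\Q$, $\KH_\Q$ for their rationalizations. The symbols $\HH(\mc C)$, $\HC(\mc C)$, $\HN(\mc C)$, $\HP(\mc C)$ stand for the Hochschild, cyclic, negative cyclic and periodic cyclic homology of $\mc C\otimes\Q$ over $\Q$. The versions relative to a $\Q$-algebra $A$ are written $\HH(-/A)$ and $\HC(-/A)$.

\section*{Introduction}
Algebraic $K$-theory is not an \'etale sheaf, but by a theorem of Thomason it becomes one after rationalization. The reason is the transfer along finite locally free maps, and for the same reason $K_\Q$ is an fppf sheaf. Perfect complexes themselves descend along every fpqc cover. It is therefore natural to ask whether $K_\Q$ does too, and more generally along which morphisms it descends.

The transfer argument does not answer these questions. A faithfully flat algebra need not be a filtered colimit of finitely presented flat algebras, see \cite[Tag 0ATE]{St}. Even when it is one, descent does not pass formally to the colimit, because $K$-theory spectra are not bounded above and totalization does not commute with filtered colimits of such spectra. In this paper we answer both questions.

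\subsection*{Main results and Outline}
Our first result concerns flat covers, see also Theorem \ref{thm3.2}.

\begin{thm}\label{thm0.1}
Let $X$ be a scheme of finite valuative dimension, for instance a noetherian scheme of finite dimension. For every faithfully flat morphism $Y\to X$, the map
$$K(X)_\Q\longrightarrow\Tot\bigl(K(Y)_\Q\rightrightarrows K(Y\times_XY)_\Q\ \cdots\bigr)$$
is an equivalence.
\end{thm}

The scheme $Y$ need not be noetherian or of finite dimension. For covers which are not flat one has to use the derived \v{C}ech nerve. We then have a complete description, see also Theorem \ref{thm3.3}.

\begin{thm}\label{thm0.2}
Let $f\colon Y\to X$ be a morphism of derived schemes, with $X$ quasi-excellent of finite dimension. The following are equivalent.
\begin{enumerate}[(1)]
\item The morphism $f$ is a $v$-cover.
\item For each $X'\to X$ with $X'$ quasi-excellent of finite dimension, $K_\Q$ satisfies descent along $Y\times_XX'\to X'$.
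\end{enumerate}
\end{thm}

In Section \ref{sec1} we study truncating invariants. For these the speed of convergence is bounded in terms of the base alone, see also Theorem \ref{thm1.3}.

\begin{thm}\label{thm0.3}
Let $F$ be a rational, finitary, truncating localizing invariant, such as $\KH_\Q$. If $X$ has valuative dimension $d<\infty$ and $Y\to X$ is a $v$-cover, then $F(Y_\bullet)$ has exponent $\leq d+1$.
\end{thm}

Section \ref{sec2} treats cyclic homology, and Section \ref{sec3} deduces Theorems \ref{thm0.1} and \ref{thm0.2}. In Section \ref{sec4} we give examples. They show that the bound $d+1$ is optimal, and that Theorem \ref{thm0.1} needs its hypothesis on $X$, see also Theorem \ref{thm4.2}.

\begin{thm}\label{thm0.4}
Over any field there is a faithfully flat map of algebras $A\to B$, with all local rings of $A$ regular noetherian, along which $K_\Q$ does not satisfy descent.
\end{thm}

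All our statements are about \v{C}ech nerves. We make no claim about hypercovers.

\subsection*{History}
\'Etale descent for $K_\Q$ is due to Thomason \cite{Tho}, see also \cite[\S 11]{TT}. Clausen, Mathew, Naumann and Noel \cite{CMNN} extended the transfer argument to finite maps of ring spectra and to all periodic localizations. Clausen and Mathew \cite{CM} proved \'etale hyperdescent under finiteness hypotheses. For the homotopy invariant theory with rational coefficients, descent along $v$-covers of finite type, that is $h$-covers, is contained in the work of Cisinski and D\'eglise \cite{CD}. For $K$-theory itself and maps which are not flat, one has the pro-descent theorem for abstract blow-ups of Kerz, Strunk and Tamme \cite{KST}, and the descent theorem for $1$-connected maps of Dundas and Rognes \cite{DR}.

Descent along covers with no finiteness condition is known for several related theories. Bhatt, Morrow and Scholze \cite[\S 3]{BMS} proved fpqc descent for Hochschild homology and its variants. \v{C}esnavi\v{c}ius and Scholze \cite{CS} proved it for cohomology with finite flat coefficients. Torsion \'etale cohomology satisfies $v$-descent, see \cite{BM}. To our knowledge, the corresponding statement for $K_\Q$ was not known.

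\subsection*{Ideas of the proofs}
Goodwillie's theorem splits $K_\Q$ into negative cyclic homology and a truncating invariant. This is the method of \cite{Cor}, \cite{CHSW} and \cite{LT}. Neither piece is finitary, so this splitting does not suit large covers. We use instead its refinement by homotopy $K$-theory, which goes back to Weibel \cite{Wei} and Corti\~nas and Thom \cite{CT}. It builds $K_\Q$ from $\HC$ and two \emph{finitary} truncating invariants.

For a finitary truncating invariant, we compute the \v{C}ech complex over a henselian valuation ring. There each finitely presented approximation of a $v$-cover has a finite flat multisection. So the complex is exact on every homotopy group, and this property does survive filtered colimits. The bound of \cite{EHIK} on the dimension of the cdh topos turns this into Theorem \ref{thm0.3}. The idea of controlling a totalization by a uniform nilpotence bound is taken from \cite{Mat}, \cite[\S 11]{BS} and \cite{CM}.

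For cyclic homology we adapt the argument of \cite[\S 3]{BMS}. To apply it to $v$-covers, we show that over a quasi-excellent $\Q$-algebra of finite dimension they all satisfy a weak form of descendability, with one and the same index.

\section{Descent for truncating invariants}\label{sec1}
In this section $F$ is a rational, finitary, truncating localizing invariant. By Zariski descent, $F(X)\simeq F(X_{\cl})$ for each derived scheme $X$. Since truncation commutes with fibre products, we may and do work with classical schemes and classical fibre products throughout the section. As $F$ is finitary, it sends cofiltered limits of schemes with affine transition maps to filtered colimits.

\subsection{Valuation ring case}

\begin{lem}\label{lem1.1}
Let $V$ be a henselian valuation ring, and let $Y\to\Spec V$ be a $v$-cover of finite presentation. Then there is a finite free $V$-algebra $V'\neq0$ with $Y(V')\neq\emptyset$.
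\end{lem}
\begin{proof}
Choose a valuation ring $W$ dominating $V$ and a point of $Y(W)$. It factors through an affine open $\Spec C$ of $Y$. Let $D$ be the image of $C$ in $W$. It is a torsion-free $V$-algebra of finite type, hence flat and of finite presentation by \cite[Tag 053E]{St}. Its closed fibre is non-empty because $W$ dominates $V$. Thus $D$ is faithfully flat.

By \cite[17.16.2]{EGA}, $D$ maps to a quasi-finite, faithfully flat $V$-algebra $D'$ of finite presentation. As $V$ is henselian, the localization of $D'$ at a point of the closed fibre is a direct factor of $D'$ which is finite over $V$, by \cite[18.5.11]{EGA}. We take it as $V'$.
\end{proof}

\begin{lem}[Key Lemma]\label{lem1.2}
Let $V$ be a henselian valuation ring, and let $Y\to\Spec V$ be any $v$-cover. For each $i\in\Z$ the complex
\begin{equation}\label{eq1.1}
0\to\pi_iF(V)\to\pi_iF(Y_0)\to\pi_iF(Y_1)\to\cdots
\end{equation}
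is exact. In particular $F(Y_\bullet)$ has exponent $\leq1$.
\end{lem}
\begin{proof}
By \cite[Tag 09MV]{St}, $Y$ is a cofiltered limit of finitely presented $V$-schemes $Y^\lambda$ with affine transition maps. Each $Y^\lambda$ is a $v$-cover, and (\ref{eq1.1}) is the filtered colimit of the complexes for the $Y^\lambda$. So we may assume that $Y$ is of finite presentation.

Take $V'$ as in Lemma \ref{lem1.1}, and let $r>0$ be its rank. Write $C$ for the complex (\ref{eq1.1}), and $C'$ for the analogous complex for $Y_{V'}\to\Spec V'$. The latter morphism has a section, so $C'$ is contractible.

The projections $g_n\colon (Y_n)_{V'}\to Y_n$ are finite and free. Hence the functors $g_{n*}$ preserve perfect complexes and commute with pullback along the face maps. We obtain maps of complexes
$$C\xrightarrow{g^*}C'\xrightarrow{g_*}C.$$
The functor $g_{n*}g_n^*=-\otimes_VV'$ is a sum of $r$ copies of the identity, so the composite is multiplication by $r$. Since $C$ is a complex of $\Q$-vector spaces, it is exact. The last assertion follows from Lemma \ref{lemA.1} (3).
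\end{proof}

\subsection{General case}
We use the following three results.
\begin{enumerate}[(a)]
\item A truncating invariant is a cdh sheaf on schemes \cite[Thm.~A.2]{LT}. (To apply this to a $\Z$-linear invariant $F$, note that $F(\Z\otimes_{\mathbb S}-)$ is truncating and agrees with $F$ on schemes.)
\item If $X$ has valuative dimension $d<\infty$, then the $\infty$-topos of cdh sheaves on finitely presented $X$-schemes has homotopy dimension $\leq d$ \cite[Thm.~2.4.15]{EHIK}.
\item The henselian valuation rings $V$ over $X$ give a conservative family of points of this site, see \cite{GK} and \cite[\S 2.4]{EHIK}. The stalk of a presheaf $G$ at $V$ is $\varinjlim G(U)$, taken over the maps from $\Spec V$ to finitely presented $X$-schemes $U$.
\end{enumerate}

\begin{thm}\label{thm1.3}
Let $X$ have valuative dimension $d<\infty$, and let $f\colon Y\to X$ be a $v$-cover. Then $F(Y_\bullet)$ has exponent $\leq d+1$. In particular $F$ satisfies descent along $f$.
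\end{thm}
\begin{proof}
For an $X$-scheme $U$ and $n\geq-1$, put
$$G_n(U)=T_n\bigl(F(U\times_XY_\bullet)\bigr).$$
Nisnevich squares and finitely presented abstract blow-up squares are stable under base change. So each presheaf $U\mapsto F(U\times_XY_m)$ is a cdh sheaf by (a), and $G_n$ is one as well.

Since $F$ is finitary and $T_n$ is a finite limit, the stalk of the $i$-th homotopy sheaf of $G_n$ at a henselian valuation ring $V$ is $\pi_iG_n(\Spec V)$. By Lemma \ref{lem1.2}, applied to $Y\times_X\Spec V$, the map $G_{n+1}\to G_n$ is zero on these stalks. By (c) it is zero on homotopy sheaves. By (b) and Lemma \ref{lemA.2}, the map $G_{n+d+1}(X)\to G_n(X)$ is zero on homotopy groups. Descent follows from Lemma \ref{lemA.1} (1).
\end{proof}

\section{Descent for cyclic homology}\label{sec2}

\subsection{Algebras of finite weak index}
Let $A$ be an ordinary commutative ring, $B$ an animated $A$-algebra, and $I_B\in D(A)$ the fibre of $A\to B$. We say that $B$ has \emph{weak index $\leq r$} over $A$ if
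$$I_B^{\otimes r}\otimes_AM\longrightarrow M$$
is zero on homotopy groups for every $M\in D(A)$. This holds in particular if $I_B^{\otimes r}\to A$ is null, that is, if $B$ is descendable of index $\leq r$ in the sense of \cite{Mat} and \cite[\S 11]{BS}.

\begin{lem}\label{lem2.1}
Let $A$ and $B$ be as above.
\begin{enumerate}[(1)]
\item If $B$ is faithfully flat, then it has weak index $\leq1$.
\item If $B$ maps to an $A$-algebra of weak index $\leq r$, then $B$ has weak index $\leq r$.
\item A filtered colimit of $A$-algebras of weak index $\leq r$ has weak index $\leq r$.
\item Suppose that $B$ has weak index $\leq r$. Let $(T_n)$ be a tower in $D(A)$ such that $(T_n\otimes_AB\otimes_AN)$ has exponent $\leq m$ for every $N\in D(A)$. Then $(T_n)$ has exponent $\leq rm$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map $\pi_*M\to\pi_*(M\otimes_AB)=\pi_*M\otimes_AB$ is injective.

(2) Given $B\to B'$, the map $I_B\to A$ factors through $I_{B'}\to A$.

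(3) The formation of $\pi_*(I_B^{\otimes r}\otimes_AM)$ commutes with filtered colimits in $B$.

(4) Let $Q$ be the cofibre of $I_B^{\otimes r}\to A$. It is an iterated extension of the $r$ objects $B\otimes_AI_B^{\otimes j}$ with $0\leq j<r$. By Lemma \ref{lemA.1} (2), the tower $(T_n\otimes_AQ)$ has exponent $\leq rm$. The maps $\pi_*T_n\to\pi_*(T_n\otimes_AQ)$ are injective by the assumption on $B$, and the result follows.
\end{proof}

The next proof follows that of \cite[Cor.~3.4]{BMS}, which treats faithfully flat maps.

\begin{prop}\label{prop2.2}
Let $A\to B$ be a map of animated $\Q$-algebras such that $\pi_0B$ has finite weak index over $\pi_0A$. Then $\HC$ satisfies descent along $A\to B$.
\end{prop}
\begin{proof}
Put $\bar A=\pi_0A$ and $\bar B=B\otimes_A\bar A$. As $\bar B$ maps to $\pi_0B$, it has finite weak index over $\bar A$ by Lemma \ref{lem2.1} (2).

Let $M\in D(\bar A)$. We first show that the augmented cosimplicial object
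$$C_M^\bullet=M\otimes_{\bar A}\HC(\bar B^\bullet/\bar A)$$
is a limit diagram. Cyclic homology commutes with base change, so for $N\in D(\bar A)$ we have
$$C_M^\bullet\otimes_{\bar A}\bar B\otimes_{\bar A}N\simeq \HC(\bar B\otimes_{\bar A}\bar B^\bullet/\bar B)\otimes_{\bar A}M\otimes_{\bar A}N.$$
The augmented cosimplicial $\bar B$-algebra $\bar B\otimes_{\bar A}\bar B^\bullet$ is split. Hence the right hand side is split, and it has exponent $\leq1$ by Lemma \ref{lemA.1} (3). Since $T_n$ commutes with tensor products, Lemma \ref{lem2.1} (4) shows that $C_M^\bullet$ has finite exponent. So it is a limit diagram.

Now $\HH(A)$ is a connective commutative algebra with $S^1$-action, and $\pi_0\HH(A)=\bar A$. For $m\geq-1$ put
$$P_m^\bullet=\bigl(\HH(B^\bullet)\otimes_{\HH(A)}\tau_{\leq m}\HH(A)\bigr)_{hS^1}.$$
The $m$-th Postnikov layer of $\HH(A)$ is $M_m=(\pi_m\HH(A))[m]$. It is a module over $\bar A$ with trivial $S^1$-action. There is an equivariant equivalence
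$$\HH(B^\bullet)\otimes_{\HH(A)}\bar A\simeq\HH(\bar B^\bullet/\bar A),$$
so the fibre of $P_m^\bullet\to P_{m-1}^\bullet$ is $C_{M_m}^\bullet$. As $P_{-1}^\bullet=0$, each $P_m^\bullet$ is a limit diagram by induction.

Finally, the fibre of $\HC(B^n)\to P_m^n$ is $(m+1)$-connective for each $n\geq-1$. Therefore $\HC(B^\bullet)\simeq\varprojlim_mP_m^\bullet$, and a limit of limit diagrams is a limit diagram.
\end{proof}

\subsection{The weak index of $v$-covers}

\begin{lem}\label{lem2.3}
Let $A$ be a regular noetherian ring of dimension $e<\infty$. Every animated $A$-algebra $B$ which is a $v$-cover has weak index $\leq e+1$.
\end{lem}
\begin{proof}
By Lemma \ref{lem2.1} (2) we may replace $B$ by $\pi_0B$. Its finitely generated subalgebras are $v$-covers, so by Lemma \ref{lem2.1} (3) we may assume that $B$ is of finite type.

By \cite[Thm.~3.12]{Ryd}, there are a proper surjection $g\colon Z\to\Spec A$ and a finite affine open cover $\{U_i\}$ of $Z$ such that $U=\coprod U_i$ maps to $\Spec B$ over $A$. Choose a closed point in each generic fibre of $g$, and replace $Z$ by the union of their closures. Then $g$ is still surjective, and $\dim Z\leq e$. By Lemma \ref{lem2.1} (2) we may assume that $B=\mc O(U)$.

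The map $j\colon U\to Z$ is affine and faithfully flat. Let $\mc I$ be the fibre of $\mc O_Z\to j_*\mc O_U$. For each quasi-coherent complex $\mc N$ on $Z$, the map $\mc I\otimes\mc N\to\mc N$ is zero on homotopy sheaves by Lemma \ref{lem2.1} (1). The Zariski $\infty$-topos of $Z$ has homotopy dimension $\leq e$ by \cite[Cor.~7.2.4.17]{HTT}. So for $M\in D(A)$, Lemma \ref{lemA.2} shows that
\begin{equation}\label{eq2.1}
R\Gamma(Z,\mc I^{\otimes(e+1)}\otimes g^*M)\longrightarrow R\Gamma(Z,g^*M)
\end{equation}
is zero on homotopy groups.

The map of algebras $g^*B\to j_*\mc O_U$ induces a map $g^*I_B\to\mc I$ over $\mc O_Z$. Hence the composite
$$I_B^{\otimes(e+1)}\otimes_AM\to M\to R\Gamma(Z,g^*M)\simeq M\otimes_AR\Gamma(Z,\mc O_Z)$$
factors through (\ref{eq2.1}). Since $A$ is regular and $g$ is proper and surjective, the map $A\to R\Gamma(Z,\mc O_Z)$ has a retraction in $D(A)$ by \cite[Thm.~1.2]{Bha}. So the second arrow is injective on homotopy groups, and the first one is zero on them.
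\end{proof}

\begin{prop}\label{prop2.4}
Let $A$ be a quasi-excellent $\Q$-algebra of finite dimension. There is an integer $r$ such that every $v$-cover $A\to B$ has weak index $\leq r$.
\end{prop}
\begin{proof}
By \cite[Thm.~1.1]{Tem}, the reduced irreducible components of $\Spec A$ have resolutions of singularities. Covering these by finitely many affine opens, we get a $v$-cover $A\to A'$ of finite type with $A'$ regular, of some finite dimension $e$. A $v$-cover of finite type of a noetherian ring is descendable by \cite[Prop.~11.25]{BS}. So $A'$ has weak index $\leq s$ over $A$ for some $s$.

Let $A\to B$ be a $v$-cover, let $M\in D(A)$, and consider the tower $T_n=I_B^{\otimes(n+1)}\otimes_AM$. The fibre of $A'\to A'\otimes_AB$ is $A'\otimes_AI_B$. So Lemma \ref{lem2.3} shows that $(T_n\otimes_AA'\otimes_AN)$ has exponent $\leq e+1$ for every $N\in D(A)$. By Lemma \ref{lem2.1} (4), the tower $(T_n)$ has exponent $\leq s(e+1)$. We can thus take $r=s(e+1)$.
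\end{proof}

\section{Descent for rational $K$-theory}\label{sec3}
For a localizing invariant $F$, put
$$LF(\mc C)=|F(\mc C\otimes\Z[\Delta^\bullet])|,\qquad F^{\nil}=\fib(F\to LF),$$
where $\Z[\Delta^n]=\Z[t_0,\dots,t_n]/(\sum t_i-1)$. These are localizing invariants which depend exactly on $F$. If $F$ is rational, finitary or truncating, then so are $LF$ and $F^{\nil}$. We have $LK_\Q=\KH_\Q$. The sequences in the next lemma are those of \cite{Wei} and \cite{CT}.

\begin{lem}\label{lem3.1}
There are fibre sequences of localizing invariants
$$K_\Q^{\nil}\to K_\Q\to\KH_\Q\qquad\text{and}\qquad E\to K_\Q^{\nil}\to\HC[1],$$
in which $\KH_\Q$ and $E$ are rational, finitary and truncating.
\end{lem}
\begin{proof}
The first sequence is the definition of $K_\Q^{\nil}$. The invariant $\KH$ is finitary because $K$ is, and it is truncating by \cite[Prop.~3.14]{LT}.

Let $K^{\inf}$ be the fibre of the Chern character $K_\Q\to\HN$. It is truncating by Goodwillie's theorem \cite{Goo}, see also \cite[\S 3]{LT}. Put $E=(K^{\inf})^{\nil}$. This is rational and truncating, and it is the fibre of $K_\Q^{\nil}\to\HN^{\nil}$.

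We compute $\HN^{\nil}$ from the fibre sequence $\HC[1]\to\HN\to\HP$. As an object with $S^1$-action, $\HH(\Q[t])$ is the sum of $\Q$ and an induced object. By the K\"unneth formula $\HP$ is therefore homotopy invariant, so $\HP^{\nil}=0$. On the other hand
$$L\HH(\mc C)\simeq\HH(\mc C)\otimes|\HH(\Q[\Delta^\bullet])|=0,$$
because the last factor is an algebra over $|\Q[\Delta^\bullet]|=0$. Taking homotopy orbits gives $L\HC=0$. It follows that $\HN^{\nil}\simeq\HC[1]$, and we get the second sequence. Since $K_\Q^{\nil}$ and $\HC$ are finitary, so is $E$.
\end{proof}

\begin{thm}\label{thm3.2}
Let $f\colon Y\to X$ be a morphism of derived schemes, with $X$ of finite valuative dimension. Assume one of the following conditions.
\begin{enumerate}[(1)]
\item The morphism $Y_{\cl}\to X_{\cl}$ is faithfully flat.
\item The morphism $f$ is a $v$-cover, and $X_{\cl}\otimes\Q$ is quasi-excellent or empty.
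\end{enumerate}
Then $K_\Q$ satisfies descent along $f$.
\end{thm}
\begin{proof}
Both $U\mapsto K(U)_\Q$ and $U\mapsto\Tot K(U\times_XY_\bullet)_\Q$ are Zariski sheaves on the quasi-compact opens of $X$. By Mayer--Vietoris induction we may assume that $X=\Spec A$.

Let $Y'$ be the disjoint union of the members of a finite affine open cover of $Y$. For $n\geq0$, the projections $Y_n\times_XY'\to Y_n$ and $Y'_n\times_XY\to Y'_n$ have sections Zariski locally, so $K_\Q$ satisfies descent along them. Computing the limit of $K(Y_\bullet\times_XY'_\bullet)_\Q$ in the two possible orders, we find
$$\Tot K(Y_\bullet)_\Q\simeq\Tot K(Y'_\bullet)_\Q$$
under $K(X)_\Q$. So we may also assume that $Y=\Spec B$.

In both cases $f$ is a $v$-cover. By Theorem \ref{thm1.3}, the invariants $\KH_\Q$ and $E$ of Lemma \ref{lem3.1} satisfy descent along $f$. The algebra $\pi_0B\otimes\Q$ has finite weak index over $\pi_0A\otimes\Q$. This is Lemma \ref{lem2.1} (1) in the first case and Proposition \ref{prop2.4} in the second. By Proposition \ref{prop2.2}, $\HC$ satisfies descent along $f$. The two fibre sequences of Lemma \ref{lem3.1} now give descent for $K_\Q^{\nil}$, and then for $K_\Q$.
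\end{proof}

\begin{thm}\label{thm3.3}
Let $f\colon Y\to X$ be a morphism of derived schemes, with $X$ quasi-excellent of finite dimension. The following are equivalent.
\begin{enumerate}[(1)]
\item The morphism $f$ is a $v$-cover.
\item For each $X'\to X$ with $X'$ quasi-excellent of finite dimension, $K_\Q$ satisfies descent along $Y\times_XX'\to X'$.
\item The same holds whenever $X'$ is the spectrum of a field or of a complete discrete valuation ring.
\end{enumerate}
\end{thm}
\begin{proof}
Since $v$-covers are stable under base change, (1) implies (2) by Theorem \ref{thm3.2}. Fields and complete discrete valuation rings are excellent, so (2) implies (3).

Assume (3). As $K(k)_\Q\neq0$ for a field $k$, no fibre of $f$ is empty. Since $X$ is noetherian, by \cite[Thm.~2.8]{Ryd} it suffices to prove the following. For each discrete valuation ring $V$ over $X$, some point of the generic fibre of $Z=Y\times_X\Spec V$ specializes to a point of the closed fibre. We may replace $V$ by its completion.

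Suppose that there is no such point. The generic fibre $Z'$ is a quasi-compact open which is stable under specialization, so it is also closed. Thus $Z=Z'\sqcup Z''$, where $Z'$ and $Z''$ are non-empty and have disjoint images in $\Spec V$. It follows that $Z_n=Z'_n\sqcup Z''_n$ for $n\geq0$, and (3) gives an isomorphism of rings
$$\Q=K_0(V)_\Q\cong\pi_0\Tot K(Z'_\bullet)_\Q\times\pi_0\Tot K(Z''_\bullet)_\Q.$$
The two factors map to the non-zero rings $K_0(Z')_\Q$ and $K_0(Z'')_\Q$, so neither is zero. This is a contradiction.
\end{proof}

Elmanto and Morrow \cite{EM} in equal characteristic, and Bouis \cite{Bou} in general, have constructed motivic complexes $\Z(j)^{\mr{mot}}$ on all schemes. They come with a natural decomposition $K_\Q\simeq\bigoplus_{j\geq0}\Q(j)^{\mr{mot}}[2j]$.

\begin{cor}
For every $j\geq0$, the presheaf $\Q(j)^{\mr{mot}}$ satisfies descent along faithfully flat morphisms to schemes of finite valuative dimension.
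\end{cor}
\begin{proof}
This follows from Theorem \ref{thm3.2}, since a retract of a limit diagram is a limit diagram.
\end{proof}

\section{Examples}\label{sec4}

\subsection{Completions and integral extensions}
Let $A$ be any noetherian local ring, with completion $\hat A$. By Theorem \ref{thm3.2} (1),
$$K(A)_\Q\simeq\Tot\bigl(K(\hat A)_\Q\rightrightarrows K(\hat A\otimes_A\hat A)_\Q\ \cdots\bigr).$$
No condition on the formal fibres is needed. If $A$ is a quasi-excellent domain of finite dimension, Theorem \ref{thm3.2} (2) gives the same formula with $\hat A$ replaced by an absolute integral closure of $A$.

For covers which are not flat, the tensor products have to be derived. The underived nerve of the $v$-cover $\Q[\varepsilon]/(\varepsilon^2)\to\Q$ is constant. The class of $1+\varepsilon$ in $K_1(\Q[\varepsilon]/(\varepsilon^2))_\Q$ is non-zero and vanishes in its totalization.

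\subsection{Projective spaces}

\begin{lem}\label{lem4.1}
Let $Y\to X$ be a morphism, and let $x_0,\dots,x_n\in K_0(X)_\Q$ vanish on $Y$. Then $x_0\cdots x_n$ lies in the image of $\pi_0T_n(K(Y_\bullet)_\Q)\to K_0(X)_\Q$.
\end{lem}
\begin{proof}
By \cite[Lem.~1.2.4.17]{HA}, $T_n$ is the total fibre of the cube $S\mapsto K(Y^S)_\Q$. Here $S$ runs through the subsets of $\{0,\dots,n\}$, and $Y^S$ is the fibre power over $X$. External products map the $(n+1)$-st tensor power of the arrow $K(X)_\Q\to K(Y)_\Q$ to this cube. On total fibres we obtain a map $T_0^{\otimes(n+1)}\to T_n$ lying over the multiplication of $K(X)_\Q$. Each $x_i$ lifts to $\pi_0T_0$, and the lemma follows.
\end{proof}

Let $k$ be a field, $X=\PP^d_k$ with $d\geq1$, and $Y$ the disjoint union of the standard affine opens. All the $Y_n$ are regular, so $K$ and $\KH$ agree on them. We have $K_0(X)=\Z[x]/(x^{d+1})$ with $x=1-[\mc O(-1)]$, and $x$ vanishes on $Y$. By Lemma \ref{lem4.1}, applied to $x^d$, the map $\pi_0T_{d-1}\to\pi_0T_{-1}$ is not zero. So the bound $d+1$ in Theorem \ref{thm1.3} is optimal.

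\subsection{A base of infinite dimension}
For $j\geq1$, let $\Spec A_j\to\PP^j_k$ be a torsor under a vector bundle whose total space is affine. For instance, take the variety of idempotent matrices of size $j+1$ and rank one. Let $\Spec B_j$ be the pullback of the cover above. By homotopy invariance $K_0(A_j)=\Z[x_j]/(x_j^{j+1})$, and $x_j$ vanishes in $K_0(B_j)$.

Let $A\subset\prod_jA_j$ be the ring of sequences which are eventually equal to a constant in $k$. Define $B\subset\prod_jB_j$ in the same way. The local rings of $A$ are $k$ and the local rings of the $A_j$.

\begin{thm}\label{thm4.2}
The map $A\to B$ is faithfully flat, and $K_\Q$ does not satisfy descent along it.
\end{thm}
\begin{proof}
The map $A\to B$ is the filtered colimit of the faithfully flat maps
$$A_1\times\dots\times A_m\times k\longrightarrow B_1\times\dots\times B_m\times k,$$
so it is faithfully flat. The same description shows that the fibre of $K(B^\bullet)_\Q\to K(k)_\Q$ is $\bigoplus_jK(B_j^\bullet)_\Q$. Hence for $n\geq0$
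$$T_n:=T_n(K(B^\bullet)_\Q)\simeq\bigoplus_jT_n(K(B_j^\bullet)_\Q).$$

Let $\Phi_{n,j}$ be the image of $\pi_0T_n(K(B_j^\bullet)_\Q)$ in $K_0(A_j)_\Q$. Put $G=\bigoplus_jK_0(A_j)_\Q$ and $\Phi_n=\bigoplus_j\Phi_{n,j}\subset G$. By Lemma \ref{lem4.1}, $x_j^j\in\Phi_{n,j}$ for $j>n$. So the series $\sum_jx_j^j$ defines an element $\xi$ of $\varprojlim_nG/\Phi_n$.

Fix $j$. The rings $B_j^n$ are regular, so Theorem \ref{thm1.3} for $\KH_\Q$ gives $\Phi_{n,j}=0$ for large $n$. Thus $\xi$ has a well-defined $j$-th component in $K_0(A_j)_\Q$, namely $x_j^j\neq0$. As this holds for every $j$, the element $\xi$ does not come from $G$. Therefore
$${\varprojlim}^1\,\Phi_n=\mr{coker}\bigl(G\to\varprojlim G/\Phi_n\bigr)\neq0.$$
The functor $\varprojlim^1$ is right exact on towers, so $\varprojlim^1\pi_0T_n\neq0$. By the Milnor sequence $\pi_{-1}\varprojlim T_n\neq0$. Since $\varprojlim T_n$ is the fibre of $K(A)_\Q\to\Tot K(B^\bullet)_\Q$, descent fails.
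\end{proof}

\appendix
\section{}
The two lemmas below are standard. We include the proofs because we use the precise bounds.

\begin{lem}\label{lemA.1}
\begin{enumerate}[(1)]
\item A tower of finite exponent has limit zero. In particular, an augmented cosimplicial spectrum of finite exponent is a limit diagram.
\item Let $T'\to T\to T''$ be a fibre sequence of towers. If $T'$ has exponent $\leq r'$ and $T''$ has exponent $\leq r''$, then $T$ has exponent $\leq r'+r''$.
\item Let $M^\bullet$ be an augmented cosimplicial spectrum such that the complex $0\to\pi_iM^{-1}\to\pi_iM^0\to\cdots$ is exact for each $i$. Then $M^\bullet$ has exponent $\leq1$. This applies in particular if $M^\bullet$ is split.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The towers of homotopy groups are pro-zero, so their $\varprojlim$ and $\varprojlim^1$ vanish.

(2) After $r''$ steps, the image of a homotopy class of $T$ vanishes in $T''$, so it comes from $T'$. After $r'$ further steps it is zero.

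(3) For $n\geq0$, the fibre of $\Tot_n\to\Tot_{n-1}$ is $N^n[-n]$, where $\pi_*N^n$ is the group of normalized $n$-cochains of $\pi_*M^\bullet$. We get fibre sequences
$$T_n\to T_{n-1}\xrightarrow{a_n}N^n[-n].$$
The map $a_0$ is the augmentation. The composite of the boundary map $N^n[-n-1]\to T_n$ with $a_{n+1}$ induces, up to sign, the differential of the normalized complex.

We claim that $\pi_*a_n$ is injective and that its image is the group of coboundaries. For $n=0$ this holds by assumption. If it holds for $n$, the boundary map identifies $\pi_*T_n$, up to a shift, with the normalized $n$-cochains modulo coboundaries. By exactness the differential maps this quotient isomorphically onto the coboundaries in degree $n+1$. This proves the claim. As $\pi_*a_n$ is injective, $T_n\to T_{n-1}$ is zero on homotopy groups.
\end{proof}

\begin{lem}\label{lemA.2}
Let $G_0\to G_1\to\dots\to G_{d+1}$ be maps of sheaves of spectra on an $\infty$-topos of homotopy dimension $\leq d$. If each of them is zero on homotopy sheaves, then $\Gamma(G_0)\to\Gamma(G_{d+1})$ is zero on homotopy groups.
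\end{lem}
\begin{proof}
After a shift it suffices to consider a class $x\in\pi_0\Gamma(G_0)$. We show by induction that its image in $\pi_0\Gamma(G_j)$ lifts to $\pi_0\Gamma(\tau_{\geq j}G_j)$. For $j=0$ this holds because $\pi_0\Gamma(\tau_{<0}G_0)=0$. The composite
$$\tau_{\geq j}G_j\to\tau_{\geq j}G_{j+1}\to(\pi_jG_{j+1})[j]$$
factors through the zero map $(\pi_jG_j)[j]\to(\pi_jG_{j+1})[j]$. So the first arrow lifts to $\tau_{\geq j+1}G_{j+1}$, which gives the induction step. Finally $\pi_0\Gamma(\tau_{\geq d+1}G_{d+1})=0$ by \cite[Lem.~7.2.1.7]{HTT}.
\end{proof}

\end{document}
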